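\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{cor}[definition]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Ups}{\Upsilon}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dil}{\operatorname{dil}}

\begin{document}
\title{Volume Spectra of Sub-Riemannian Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

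\begin{abstract}
The volume of a Riemannian manifold can be recovered from the min-max areas of
large families of hypersurfaces. This is the Weyl law conjectured by Gromov and
proved by Liokumovich, Marques and Neves. We establish the corresponding law
for the horizontal perimeter on every compact sub-Riemannian manifold, with no
hypothesis on the singular set. On the boundary of a pseudoconvex domain of
finite type in $\C^2$, the measure that appears is Fefferman's hypersurface
measure.
\end{abstract}
\maketitle

\section{Introduction}\label{sec_intro}

Let $M$ be a connected manifold of dimension $n\geq2$ with a smooth positive
measure $\mu$, and let $X_1,\dots,X_l$ be smooth vector fields whose iterated
brackets span every tangent space. The \emph{horizontal perimeter} of a
measurable set $E$ in an open set $U\Subset M$ is
\[
 P(E;U)=\sup\Big\{\int_E\sum_i\operatorname{div}_\mu(\varphi_iX_i)\,d\mu:\
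 \varphi\in C^1_c(U;\R^l),\ |\varphi|\leq1\Big\}.
\]
Let $\cC(U)$ be the space of measurable subsets of $U$, modulo null sets, with
the $L^1$ distance. Complementation $T:E\mapsto U\setminus E$ is a free
involution that preserves $P$, and $\cC(U)/T$ plays the role of the space of
hypersurfaces mod $2$. Let $w$ be the Stiefel--Whitney class of this double
cover. A \emph{$p$-sweepout} is a continuous map $\Phi$ from a finite complex
to $\cC(U)/T$ with $\Phi^*w^p\neq0$. The \emph{volume spectrum} of $U$ is the
sequence of widths
\[
 \omega_p(U)=\inf\Big\{\sup_yP(\Phi(y);U):\ \Phi\text{ is a $p$-sweepout}\Big\}.
\]

In Riemannian geometry, Gromov \cite{Gr1} proposed these numbers as a nonlinear
counterpart of the eigenvalues of the Laplacian. He and Guth \cite{Gu} found
their order of growth, and he conjectured in \cite[8.4]{Gr2} that they obey a
Weyl law. Liokumovich, Marques and Neves \cite{LMN} proved that
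\begin{equation}\label{eq_LMN}
 \omega_p(M)\sim a_n\operatorname{vol}(M)^{\frac{n-1}{n}}\,p^{\frac1n}
\end{equation}
as $p\to\infty$, and Chodosh and Mantoulidis \cite{CM} computed
$a_2=\sqrt\pi$. The law has since been extended to cycles of higher codimension
\cite{GL,St,W} and, by De Rosa and Halavati \cite{DH}, to anisotropic
integrands. In all these results the area functional is comparable to a
Riemannian one.

Does the volume spectrum obey a Weyl law in sub-Riemannian geometry? For the
eigenvalues of the sub-Laplacian, M\'etivier \cite{Me} proved such a law in
the equiregular case, and singular structures are studied in \cite{CHT}. For
the widths the question has, to our knowledge, been open even on the standard
CR three-sphere. The proof of \eqref{eq_LMN} cuts the manifold into pieces of
fixed size and places them all, almost isometrically, in one Euclidean space.
This cannot be done here. The tangent groups at different points need not be
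isomorphic \cite{Va}, and a manifold need not be locally bi-Lipschitz to its
tangent group \cite{LOW}. The perimeters of two nearby distributions are not
comparable either, since a surface element tangent to just one of them has zero
area for that one only.

We answer the question in full. Let $n_j(x)$ be the dimension of the span at
$x$ of the brackets of length at most $j$, and let
$Q(x)=\sum_jj\,(n_j(x)-n_{j-1}(x))$ be the homogeneous dimension at $x$. A
\emph{Jordan set} is a nonempty, relatively compact open set whose boundary has
measure zero. A closed manifold is a Jordan set in itself.

\begin{theorem}\label{thm_main}
Let $\Om\subset M$ be a Jordan set, $Q=\min_{x\in\Om}Q(x)$ and
$\Om_0=\{x\in\Om:Q(x)=Q\}$. Then
\begin{equation}\label{eq_main}
 \omega_p(\Om)\sim\left(\int_{\Om_0}\sigma\,d\mu\right)^{\frac{Q-1}{Q}}
 p^{\frac1Q}
\end{equation}
as $p\to\infty$. Here $\sigma$ is a positive, bounded, continuous function on
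the open set $\Om_0$, and $\sigma(x)$ depends only on the tangent Carnot group
at $x$ with its induced Haar measure.
\end{theorem}

The density $\sigma$ is defined in Lemma \ref{lem_model}. We do not know its
value for any nonabelian group. The theorem shows that the widths are governed
by the \emph{smallest} homogeneous dimension, and that the singular set never
contributes. Eigenvalues behave differently. For the Grushin fields
$\partial_x$, $x\partial_y$, the singular line produces a logarithmic factor
in the eigenvalue count (see \cite{CHT}). By contrast, \eqref{eq_main} and
\cite{CM} give $\omega_p(\Om)^2\sim\pi p\int_\Om|x|\,dx\,dy$ for Lebesgue
measure.

Now let $M$ be the boundary of a smooth domain $D\Subset\C^2$. Take for $\mu$
the Euclidean surface measure, and for $X_1,\dots,X_4$ the orthogonal
projections of the coordinate fields onto the complex tangent lines. These
data are merely Euclidean, but the measure in \eqref{eq_main} turns out to be
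invariant under volume-preserving biholomorphisms.

\begin{cor}\label{cor_fef}
There is a constant $c>0$ with the following property. If $D\Subset\C^2$ is a
smooth pseudoconvex domain of finite type and $\sigma_D$ is its Fefferman
hypersurface measure, then
\[
 \omega_p(\partial D)\sim c\left(\int_{\partial D}\sigma_D\right)^{\frac34}
 p^{\frac14}.
\]
\end{cor}

We follow the plan by which Gupta \cite{Gup}, building on Gruber \cite{Gru},
obtained Fefferman's measure from polyhedral approximation. One extracts a
constant from a model group by means of its translations and dilations. One
then transfers it to small pieces of the manifold, and shares the complexity
among the pieces according to H\"older's inequality, which here reads
\begin{equation}\label{eq_holder}
 \sum_a s_a^{1-1/Q}p_a^{1/Q}\leq
 \Big(\sum_as_a\Big)^{1-1/Q}\Big(\sum_ap_a\Big)^{1/Q}.
\end{equation}
Two changes are needed. First, the transfer in \cite{Gup} uses Darboux
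coordinates, which are not available. We use instead pieces of size
$Rp^{-1/Q}$ with $R$ fixed, so that only a fixed compact family of sets has to
be transferred. Second, a sweepout cannot choose one allocation $(p_a)$; it has
to pass through all of them. We therefore construct in the model a single
\emph{flag} of sweepouts that is efficient for all values of $p_a$ at once
(Lemma \ref{lem_flag}), and multiply these flags. This is the main new step.
The lower bound rests on the Lusternik--Schnirelmann argument of
\cite{Gr2,Gu,LMN}.

\medskip
\noindent{\bf Organization of the paper.} Section \ref{sec_prelim} fixes
notation and states the results we quote. Section \ref{sec_tech} contains the
tools for cutting and pasting. We treat Carnot groups in Section
\ref{sec_model} and pass to small subsets of $M$ in Section \ref{sec_local}.
The theorem and its corollary are proved in Section \ref{sec_proof}. An
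approximation lemma used in Section \ref{sec_model} is proved in the appendix.

\section{Preliminaries}\label{sec_prelim}

Chains, homology and cohomology have coefficients in $\mathbb Z_2$. We write
$B(x,\varrho)$ for the open balls of the Carnot--Carath\'eodory distance
$\dist$, and use only relatively compact balls. The letter $C$ denotes
constants that may change from line to line.

The horizontal variation of a function $u$ is defined by the same supremum as
$P$, with $u$ in place of $1_E$. It is lower semicontinuous in $L^1$. When
$P(E;U)$ is finite, $P(E;\cdot)$ extends to a measure on $U$. If $E$ has finite
Euclidean perimeter in a chart in which $d\mu=f\,dx$, then
\begin{equation}\label{eq_area}
 P(E;U)=\int_{U\cap\partial^*E}
 \Big(\sum_i\langle X_i,\mathbf n_E\rangle^2\Big)^{1/2}f\,d\cH^{n-1}.
\end{equation}
The horizontal gradient of $\dist(x,\cdot)$ has length at most $1$ almost
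everywhere. We use four further known facts.

\smallskip
\noindent(F1) \emph{Geometry of balls} \cite[Theorems 1 and 7]{NSW}. Uniformly
for $x\in\overline\Om$ and small $\varrho$,
\[
 \mu(B(x,\varrho))\asymp\sum_{j=Q}^{Q'}v_j(x)\varrho^j .
\]
The $v_j\geq0$ are continuous and have no common zero, and $v:=v_Q$ is positive
at $x\in\Om$ exactly when $x\in\Om_0$. In particular $\mu$ is doubling.
Moreover, $B(x,\varrho)$ lies in a chart with coordinate range $(-1,1)^n$ in
which the fields $\varrho X_i$ are bounded by $C$ and the density of $\mu$ is
at most $C\mu(B(x,\varrho))$.

\smallskip
\noindent(F2) \emph{Tangent groups} \cite{Be,Je}. The $n_j$ are lower
semicontinuous, so they are constant near each $x_0\in\Om_0$. Near $x_0$ there
are privileged coordinates that depend smoothly on their center $x$. Magnify
them by the weighted dilation $\dil_{1/r}$. As $(x,r)\to(x_0,0)$, the
\emph{rescaled structure} $(rX_i,\,r^{-Q}\mu)$ converges in
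$C^\infty_{\rm loc}(\R^n)$ to a limit $(\hat X_i,\hat\mu)$, and $\dist/r$
converges locally uniformly to the distance of the limit. The limit is a
\emph{model}: a Carnot group $\G=\R^n$ of homogeneous dimension $Q$, with
left-invariant fields $\hat X_i$ spanning the first layer, and a Haar measure
$\hat\mu$. We write $\hat B_R$ for its balls centered at $0$. It follows that
\begin{equation}\label{eq_balls}
 \mu(B(x,\varrho))=(b(x)+o(1))\varrho^Q\qquad(\varrho\to0)
\end{equation}
locally uniformly on $\Om_0$, with $b$ positive and continuous. Rescaling
multiplies perimeters by $r^{1-Q}$.

\smallskip
\noindent(F3) \emph{Smooth approximation} \cite{FSS,GN}. If $U\subset\G$ is
bounded and open and $P(E;U)<\infty$, there are sets $E_j\to E$ in $\cC(U)$,
with smooth boundary in $U$, such that $P(E_j;U)\to P(E;U)$. (These references
approximate by smooth functions. Sets are obtained from the coarea formula and
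Sard's theorem.) The measures $P(E_j;\cdot)$ then converge to $P(E;\cdot)$
against bounded continuous functions.

\smallskip
\noindent(F4) \emph{The index} \cite{FR}. For a compact metric space $A$ with a
free involution $T$, let $\ind A$ be the least $j$ such that $w^j=0$ in the
\v Cech cohomology of $A/T$. The index is finite, and it is subadditive for
unions of closed invariant sets. If there is an equivariant map $A\to A'$, then
$\ind A\leq\ind A'$. If $A$ lies in a larger metric space with a free
involution, then $w^{\ind A}$ vanishes on a neighborhood of $A/T$.

\smallskip
We will bound the widths from below by a counting function, and from above by
flags.

\begin{definition}
Let $\cK(U,L)=\{E\in\cC(U):P(E;U)\leq L\}$, and let $N(U,L)$ be the supremum of
the indices of its compact invariant subsets.
\end{definition}

\begin{definition}
A \emph{flag} on $U$ is a sequence of singular chains $h_q\in C_q(\cC(U))$,
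$q\geq0$, such that $h_0$ has augmentation $1$ and
\[
 \partial h_q=(1+T)h_{q-1},\qquad q\geq1.
\]
Let $P(h_q;U)$ be the supremum of $P(\cdot\,;U)$ on the images of the simplices
of $h_q$. For $\tau>0$, put
\[
 \Ups_\tau(U)=\inf_{h}\ \sup_{q\geq0}\ \big(P(h_q;U)-\tau q\big).
\]
For any set $S$, put
\[
 \Gamma_\tau(S)=\inf\sum_i\left(\Ups_\tau(B_i^+)
 +\frac{\mu(B_i^+)}{\theta_i\varrho_i}\right).
\]
This infimum is over all finite covers of $S$ by balls $B(x_i,\varrho_i)$ and
all $\theta_i\in(0,1]$, with $B_i^+=B(x_i,(1+\theta_i)\varrho_i)$.
\end{definition}

The set function $\Gamma_\tau$ is monotone and subadditive, and it is
nonincreasing in $\tau$. The hemispheres of $S^0\subset S^1\subset\cdots$
satisfy the flag relations, and such chains are a classical tool for the
Borsuk--Ulam theorem \cite{Wa}. The idea of charging $\tau$ for each dimension
is borrowed from the $\Ups$-invariant of knots \cite{OSS}.

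\section{Some Technical Lemmas}\label{sec_tech}

The first lemma is the Lusternik--Schnirelmann inequality, written for $N$.

\begin{lemma}\label{lem_LS}
If $N(U,L)\leq p$, then $\omega_p(U)\geq L$. If $U_1,\dots,U_k\subset U$ are
disjoint open sets and $L\leq\sum L_i$, then $N(U,L)\leq\sum N(U_i,L_i)$.
\end{lemma}

\begin{proof}
The preimage in $\cC(U)$ of the image of a $p$-sweepout is compact and has
index greater than $p$. This gives the first claim. For the second,
$\cK(U,L)$ is covered by the closed invariant sets
$\{P(\cdot\,;U_i)\leq L_i\}$, and restriction maps the $i$th of them
equivariantly to $\cK(U_i,L_i)$. Now apply (F4).
\end{proof}

The next lemma allows local constructions to be superposed.

\begin{lemma}\label{lem_paste}
For every open $U\Subset M$,
\[
 \omega_p(U)\leq\Ups_\tau(U)+\tau p\qquad\text{and}\qquad
 \Ups_\tau(U)\leq\Gamma_\tau(U).
\]
\end{lemma}

\begin{proof}
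{\bf 1.} Let $\pi$ be the projection of a double cover and $\tr$ its transfer,
so that $\tr\pi=1+T$ and $\pi\tr=0$. The connecting homomorphism of the
transfer sequence is the cap product with $w$. For a flag $h$, the chains
$\pi h_q$ are therefore cycles with $w\frown[\pi h_q]=[\pi h_{q-1}]$, and so
$\langle w^p,[\pi h_p]\rangle=1$. The finite complex formed by the simplices of
$\pi h_p$ carries a $p$-sweepout. This proves the first inequality.

{\bf 2.} Take a cover of $U$ as in the definition of $\Gamma_\tau$. Choose
$\varrho_i'\in(\varrho_i,(1+\theta_i)\varrho_i)$ at which the monotone function
$t\mapsto\mu(B(x_i,t))$ has a derivative not exceeding
$e_i:=\mu(B_i^+)/(\theta_i\varrho_i)$. Given $E_i\in\cC(B_i^+)$, let
$\Pi(E_1,\dots,E_k)\subset U$ agree at each point with $E_i$, where $i$ is the
last index for which the point lies in $B(x_i,\varrho_i')$. The map $\Pi$ is
continuous, and it is equivariant for the diagonal involution. We claim that
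\begin{equation}\label{eq_paste}
 P(\Pi(E_1,\dots,E_k);U)\leq\sum_i\big(P(E_i;B_i^+)+e_i\big).
\end{equation}
Let $\chi_i$ be the function of $\dist(x_i,\cdot)$ that falls linearly from $1$
to $0$ on $[\varrho_i',\varrho_i'+t]$. Put $u_0=0$ and
$u_i=\chi_i1_{E_i}+(1-\chi_i)u_{i-1}$. Since $0\leq u_{i-1}\leq1$, the product
rule shows that the variation of $u_i$ exceeds that of $u_{i-1}$ by at most
$P(E_i;B_i^+)+\int|X\chi_i|\,d\mu$. As $t\to0$, this integral has upper limit
at most $e_i$, and $u_k\to1_\Pi$ on $U$. Lower semicontinuity gives
\eqref{eq_paste}.

{\bf 3.} If $h$ and $h'$ satisfy the flag relations in two spaces, set
$H_q=\sum_{a+b=q}h_a\times T^ah_b'$. (This is the usual diagonal map of the
periodic resolution of $\mathbb Z_2$.) Then
\begin{align*}
 \partial H_q&=\sum_{a+b=q-1}\big((1+T)h_a\times T^{a+1}h_b'
 +h_a\times T^a(1+T)h_b'\big)\\
 &=(1+T\times T)H_{q-1}.
\end{align*}
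Apply this repeatedly to flags $h^i$ on the $B_i^+$, and push the result
forward by $\Pi$. We obtain a flag on $U$. By \eqref{eq_paste}, its $q$th chain
has perimeter at most
\[
 \max_{q_1+\dots+q_k=q}\sum_i\big(P(h^i_{q_i};B_i^+)+e_i\big)
 \leq\tau q+\sum_i\Big(\sup_j\big(P(h_j^i;B_i^+)-\tau j\big)+e_i\Big).
\]
Taking infima finishes the proof.
\end{proof}

The following rough bound will dispose of the singular set, and of whatever a
packing leaves uncovered.

\begin{lemma}\label{lem_rough}
For small $r>0$ there are radii $\varrho(x)$, $x\in\Om$, such that for all
$S\subset\Om$ and $\tau\geq r^{Q-1}/Q$,
\[
 \Gamma_\tau(S)\leq\frac Cr\,\sup_S(v+\varrho)^{\frac1{Q-1}}\,\mu(S^*),
 \qquad\text{where } S^*=\bigcup_{x\in S}B(x,\varrho(x)).
\]
The constant does not depend on $S$ or $r$. The radii tend to $0$ uniformly as
$r\to0$, and $\varrho\leq C_Kr$ on each compact $K\subset\Om_0$.
\end{lemma}

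\begin{proof}
Fix a small $c_0>0$. Let $\varrho(x)$ be the least $\varrho\in2^{\mathbb Z}$
with $\mu(B(x,\varrho))\geq c_0r^{Q-1}\varrho$. By (F1), it exists, has the
last two stated properties, and satisfies
\begin{equation}\label{eq_radii}
 \frac{\mu(B(x,10\varrho))}{\varrho}\leq Cc_0r^{Q-1},\qquad
 c_0\Big(\frac r\varrho\Big)^{Q-1}\leq C(v(x)+\varrho).
\end{equation}
Let $\xi$ be the first coordinate of the chart that (F1) provides for
$B(x,10\varrho)$. By \eqref{eq_area} and \eqref{eq_radii}, every level set of
$\xi$ has horizontal area at most $Cc_0r^{Q-1}$, and this is at most $\tau$ if
$c_0$ is small. The map $f\mapsto\{f(\xi)>0\}$ is continuous and equivariant on
the unit sphere $S^q$ of real polynomials of degree at most $q$. Its values
have perimeter at most $\tau q$. The images of the hemispheres form a flag, and
hence $\Ups_\tau(B(x,10\varrho))\leq0$.

By Vitali's lemma there are disjoint balls $B_i=B(x_i,\varrho(x_i))$, with
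$x_i\in S$, whose fivefold enlargements cover $S$. They are finite in number,
because the radii are bounded below. Taking $\theta_i=1$, we get
$\Gamma_\tau(S)\leq C\sum\mu(B_i)/\varrho(x_i)$. Now use the second inequality
in \eqref{eq_radii}.
\end{proof}

A general Carnot group has no lattice. In place of the Heisenberg tiling of
\cite{Gup}, we use packings at widely separated scales, as in \cite{OW}.

\begin{lemma}\label{lem_pack}
Let $K\subset\Om_0$ be compact and $\eps>0$. There are $J$ and $\Lambda$ with
the following property. Let $V\subset K$ be a Jordan set, and let
$r_1,\dots,r_J>0$ satisfy $r_j\geq\Lambda r_{j+1}$, with $r_1$ small enough in
terms of $V$. Then $V$ contains finitely many disjoint balls with radii in
$\{r_1,\dots,r_J\}$ such that the $(r_J/\Lambda)$-neighborhood of the uncovered
part of $V$ has measure at most $\eps\mu(V)$.
\end{lemma}

\begin{proof}
Consider any family of disjoint balls $B(x,\varrho)\subset V$ with
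$\varrho\leq r_1$. Form the union of the shells
$B(x,(1+1/\Lambda)\varrho)\setminus B(x,(1-1/\Lambda)\varrho)$ and of the
$r_1$-neighborhood of $\partial V$. By \eqref{eq_balls}, this union has measure
at most $\eps\mu(V)/4$ when $\Lambda$ is large and $r_1$ is small.

Put $V_0=V$. Obtain $V_j$ from $V_{j-1}$ by removing a maximal family of
disjoint balls of radius $r_j$ contained in $V_{j-1}$. The doubles of these
balls cover $V_{j-1}$, except for points in the union just described for the
earlier balls. Hence, with $c>0$ given by the doubling property,
\[
 \mu(V_j)\leq\mu(V_{j-1})-c\big(\mu(V_{j-1})-\eps\mu(V)/4\big).
\]
Thus $\mu(V_J)\leq\eps\mu(V)/2$ for a suitable $J$. Passing to the neighborhood
adds at most $\eps\mu(V)/4$.
\end{proof}

\section{Sweeping Out Model Domains}\label{sec_model}

In this section we work in a model $\G$. The preceding lemmas apply there, with
any large ball as $\Om=\Om_0$. Left translations preserve $N$, and
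\begin{equation}\label{eq_dil}
 N(\dil_RU,R^{Q-1}L)=N(U,L).
\end{equation}
We begin with a compactness statement.

\begin{lemma}\label{lem_usc}
Let $U\subset\G$ be bounded and open. Then $\cK(U,L)$ is compact, and so
$N(U,L)<\infty$. If structures $(X^j,\mu^j)$ converge to $(\hat X,\hat\mu)$ in
$C^\infty_{\rm loc}$, their counting functions satisfy $N^j(U,L)\leq N(U,L)$
for large $j$.
\end{lemma}

\begin{proof}
We claim that any sequence with $P^j(E_j;U)\leq L$ has a subsequence converging
to an element of $\cK(U,L)$; compare \cite{DV}. Fix $U'\Subset U$ and a small
$\eps>0$. By the bracket condition there are $i_1,\dots,i_n$ and $t^0\in\R^n$,
$|t^0|<\eps$, such that
$t\mapsto\exp(t_1\hat X_{i_1})\cdots\exp(t_n\hat X_{i_n})$ is a local
diffeomorphism at $t^0$. Let $\Psi^j_t$ be the corresponding composition of
flows of the fields $X^j_i$. By left invariance and smooth convergence,
$t\mapsto\Psi^j_t(x)$ is a diffeomorphism on a fixed neighborhood of $t^0$,
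with uniform bounds for $x\in U'$ and large $j$.

Average $1_{E_j}\circ\Psi_t^j$ against a smooth probability density supported
near $t^0$. The resulting functions are equicontinuous on $U'$. They are within
$C\eps L$ of $1_{E_j}$ in $L^1(U')$, because a horizontal flow for time $t$
moves $1_{E_j}$ by at most $C|t|L$ in this norm. As $\eps$ and $U'$ are
arbitrary, $(E_j)$ is precompact in $\cC(U)$. The definition of $P$ shows that
its limit points have perimeter at most $L$. This proves the claim.

Applied to a constant sequence of structures, the claim gives compactness. In
general it shows that $\cK^j(U,L)$ eventually lies in any given neighborhood of
$\cK(U,L)$. Now use (F4).
\end{proof}

\begin{lemma}\label{lem_model}
There is a constant $\sigma=\sigma(\G,\hat X,\hat\mu)\in(0,\infty)$ such that,
for every Jordan set $V\subset\G$,
\[
 N(V,L)\sim\frac{L^Q}{(\sigma\hat\mu(V))^{Q-1}}\qquad\text{as }L\to\infty.
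\]
\end{lemma}

\begin{proof}
Write $|V|=\hat\mu(V)$ and $\phi_V(L)=N(V,L)|V|^{Q-1}L^{-Q}$. By
\eqref{eq_dil},
\[
 c:=\liminf_{L\to\infty}\phi_{\hat B_1}(L)
 =\liminf_{R\to\infty}\frac{N(\hat B_R,|\hat B_R|)}{|\hat B_R|}.
\]

{\bf 1.} We check that $0<c<\infty$. A maximal family of disjoint unit balls in
$\hat B_R$ has cardinality comparable to $|\hat B_R|$. So
$N(\hat B_R,|\hat B_R|)\leq C|\hat B_R|\,N(\hat B_1,C)$ by Lemma \ref{lem_LS},
and $c<\infty$ by Lemma \ref{lem_usc}. Lemmas \ref{lem_paste} and
\ref{lem_rough}, with $r=p^{-1/Q}$, give $\omega_p(\hat B_1)<Cp^{1/Q}$. Hence
$N(\hat B_1,Cp^{1/Q})>p$, and $c>0$.

{\bf 2.} We show that $\limsup\phi_V\leq c$. Given $\eps$, take $J$ and
$\Lambda$ from Lemma \ref{lem_pack}. Choose $R_1,\dots,R_J$ with
$R_j\geq\Lambda R_{j+1}$ and
$N(\hat B_{R_j},|\hat B_{R_j}|)\leq(c+\eps)|\hat B_{R_j}|$. For small $r$, pack
$V$ with balls $B$ of radii $R_jr$. By \eqref{eq_dil}, each satisfies
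$N(B,|B|/r)\leq(c+\eps)|B|r^{-Q}$. Lemma \ref{lem_LS} gives
\[
 N\big(V,(1-\eps)|V|/r\big)\leq(c+\eps)|V|r^{-Q}.
\]
Let $r\to0$ and then $\eps\to0$. In particular, $\phi_B\to c$ for every ball
$B$.

{\bf 3.} For the lower limit, take a ball $B\Supset V$ and put
$W=B\setminus\overline V$. Then
\[
 N(V,|V|/r)\geq N(B,|B|/r)-N(W,|W|/r)\geq(c|V|-o(1))\,r^{-Q}.
\]
So $\phi_V\to c$, and we set $\sigma=c^{-1/(Q-1)}$.
\end{proof}

Let $s=\sigma\hat\mu(\hat B_R)$. Lemma \ref{lem_model} says that reaching index
$q$ in $\hat B_R$ requires perimeter about
\[
 s^{1-1/Q}q^{1/Q}\leq\Big(1-\frac1Q\Big)s+\frac qQ .
\]
The families that achieve this for different $q$ are unrelated, however, and
Lemma \ref{lem_paste} requires a flag. We will cut all of them out of one
family on a much larger set, by forcing most of its perimeter to lie outside
$\hat B_R$. A family of subsets of $U$ is called \emph{tame} if their Euclidean
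perimeters in $U$ are uniformly bounded.

\begin{lemma}\label{lem_flag}
Let $\eps\in(0,1)$ and $A\geq1$. Let $R$ be sufficiently large,
$s=\sigma\hat\mu(\hat B_R)$ and $q_0=\lceil As\rceil$. Then there are chains
$h_0,\dots,h_{q_0}$ in $\cC(\hat B_R)$ that satisfy the flag relations, take
values in a tame family, and obey
\[
 P(h_q;\hat B_R)\leq L_q:=\Big(1-\frac1Q+\eps\Big)s+\frac qQ,
 \qquad 0\leq q\leq q_0.
\]
\end{lemma}

\begin{proof}
{\bf 1.} Put $\gamma=\eps/4$, and fix an integer $k\geq8A^2/\gamma^2$. Choose
$k$ balls of measure $\gamma\hat\mu(\hat B_1)$ whose closures are disjoint from
each other and from that of $\hat B_1$. Let $W_1,\dots,W_k$ be their images
under $\dil_R$, and set
\[
 V=\hat B_R\cup W_1\cup\dots\cup W_k,\qquad d=\lfloor k\gamma s\rfloor .
\]
We have $\sigma\hat\mu(V)=(1+k\gamma)s$ and
$(1+k\gamma)^{1-1/Q}(k\gamma)^{1/Q}\leq1-1/Q+k\gamma$. Apply Lemma
\ref{lem_model} to a slightly larger Jordan set than $\dil_{1/R}V$, and then
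use \eqref{eq_dil} and Lemma \ref{lem_tame}. For large $R$ this yields a finite
complex $Y$ with a free involution and $\ind Y>d$, and a tame equivariant
family $E:Y\to\cC(V)$ with
\begin{equation}\label{eq_total}
 P(E(y);V)\leq\Big(1-\frac1Q+k\gamma+\gamma\Big)s .
\end{equation}
Write $\overline Y=Y/T$, and fix $z\in H_d(\overline Y)$ with
$\langle w^d,z\rangle=1$.

{\bf 2.} For $0\leq q\leq q_0$, write $d-q=j_1(q)+\dots+j_k(q)$, where the
integers $j_t(q)$ differ by at most one and are nonincreasing in $q$. They lie
in $[\gamma s/2,\gamma s+1]$. For $j$ in this range, put
\[
 \ell_j=(\gamma s)^{1-1/Q}j^{1/Q}-\gamma s/k .
\]
If $R$ is large, then $\ell_j\leq\gamma s$, and $N(W_t,\ell_j)\leq j$ by Lemma
\ref{lem_model}. Since $(1-x)^{1/Q}\geq1-x/Q-x^2$ on $[0,1/2]$,
\[
 \sum_t\ell_{j_t(q)}\geq k\gamma s-\frac qQ-\frac{q^2}{k\gamma s}-\gamma s-O(k)
 \geq k\gamma s-\frac qQ-2\gamma s .
\]
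Comparing with \eqref{eq_total}, we obtain the following.
\begin{equation}\label{eq_force}
 \begin{gathered}
 \text{If $P(E(y);W_t)>\ell_{j_t(q)}$ for all $t$ with at most one exception,}\\
 \text{then $P(E(y);\hat B_R)\leq L_q$.}
 \end{gathered}
\end{equation}

{\bf 3.} The set $\{y:P(E(y);W_t)\leq\ell_j\}$ is closed and has index at most
$j$. Let $A_{t,j}\subset\overline Y$ be the union of the closed simplices that
meet its image. After a fine subdivision, (F4) shows that $w^j$ vanishes on
$A_{t,j}$. So $w^j$ lifts to a class $u_{t,j}\in H^j(\overline Y,A_{t,j})$.

Let $\overline Y_q$ be the union of the closed simplices on which
$P(E(\cdot);\hat B_R)\leq L_q$. These subcomplexes increase with $q$. If $A'$
is a subcomplex with $\overline Y=A'\cup\overline Y_q$, then $z$ defines by
excision a class in $H_d(\overline Y_q,A'\cap\overline Y_q)$. Every
$u\in H^*(\overline Y,A')$ then has a cap product
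$u\frown z\in H_*(\overline Y_q)$. By \eqref{eq_force}, this applies to
$A'=\bigcup_tA_{t,j_t(q)}$, even if one term of the union is left out. Define
\[
 c_q=\Big(\prod_tu_{t,j_t(q)}\Big)\frown z\ \in H_q(\overline Y_q).
\]
The augmentation of $c_0$ is $\langle w^d,z\rangle=1$. For $q\geq1$ there is
exactly one $t$ with $j_t(q-1)\neq j_t(q)$. Put $j=j_t(q)$ and
\[
 z'=\Big(\prod_{t'\neq t}u_{t',j_{t'}(q)}\Big)\frown z\ \in
 H_{q+j}(\overline Y_q).
\]
By naturality, $c_q=w^j\frown z'$, while the image of $c_{q-1}$ in
$H_{q-1}(\overline Y_q)$ is $w^{j+1}\frown z'$. Therefore
\begin{equation}\label{eq_compat}
 w\frown c_q=c_{q-1}\quad\text{in }H_{q-1}(\overline Y_q).
\end{equation}

{\bf 4.} We now construct chains $h_q$ in $Y$, lying over $\overline Y_q$, such
that $\pi h_q$ is a cycle representing $c_q$. Let $h_0$ lift a representative
of $c_0$. Given $h_{q-1}$, let $h$ lift a representative of $c_q$. Then
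$\partial h=\tr g$, where $g$ represents $w\frown c_q$. By \eqref{eq_compat},
$g+\pi h_{q-1}=\partial e$ for a chain $e$ in $\overline Y_q$. The chain
$h_q=h+\tr e$ satisfies $\pi h_q=\pi h$ and
$\partial h_q=\tr\pi h_{q-1}=(1+T)h_{q-1}$. Finally, push these chains forward
by $y\mapsto E(y)\cap\hat B_R$.
\end{proof}

\section{Local Estimates Via Tangent Groups}\label{sec_local}

For $x\in\Om_0$, let $\sigma(x)$ be the constant of Lemma \ref{lem_model} for
the tangent group at $x$. In this section we fix $x_0\in\Om_0$ and
$\eps\in(0,1/10)$, and write
\[
 \sigma_0=\sigma(x_0),\qquad \tau=\tau(r)=\Big(\frac1Q+\eps\Big)r^{Q-1}.
\]
We first treat balls whose radius is a large fixed multiple of $r$.

\begin{lemma}\label{lem_ball}
Let $R$ be sufficiently large. If $(x,r)$ is close enough to $(x_0,0)$,
depending on $R$, then $B=B(x,Rr)$ satisfies
\[
 N\Big(B,\frac{\sigma_0\mu(B)}r\Big)\leq(1+\eps)\frac{\sigma_0\mu(B)}{r^Q},
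 \qquad
 \Gamma_\tau(B)\leq\Big(1-\frac1Q+\eps\Big)\frac{\sigma_0\mu(B)}r .
\]
\end{lemma}

\begin{proof}
We pass to the rescaled structure of (F2), in which the two claims take the
same form with $r=1$. There $\sigma_0\mu(B)$ tends to
$s=\sigma_0\hat\mu(\hat B_R)$. Fix $\theta>0$, small in terms of $\eps$, and
let $B^+$ be the concentric ball of radius $(1+\theta)R$. Eventually
\[
 \hat B_{(1-\theta)R}\subset B\subset B^+\subset\hat B_{(1+2\theta)R}.
\]

{\bf 1.} By Lemmas \ref{lem_LS} and \ref{lem_usc}, $N(B,\sigma_0\mu(B))$ is
eventually at most the value of $N(\hat B_{(1-\theta)R},(1+\theta)s)$ in the
model. By Lemma \ref{lem_model}, this is at most $(1+\eps/2)s$ when $R$ is
large. The first claim follows.

{\bf 2.} Lemmas \ref{lem_paste} and \ref{lem_rough}, applied before rescaling,
give a flag $g$ on $B^+$ with
\[
 P(g_j;B^+)\leq C_1s+j/Q,\qquad j\geq0.
\]
The constant $C_1$ does not depend on $R$, because for large $R$ the set
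$(B^+)^*$ lies in the concentric ball of radius $3R$. Apply Lemma
\ref{lem_flag} to $\hat B_{(1+2\theta)R}$, with $\eps/4$ in place of $\eps$ and
with $A=(C_1+1)/\eps$. Restrict the resulting chains to $B^+$. They take values
in a tame family that does not depend on $(x,r)$. By \eqref{eq_area}, the
rescaled perimeter converges uniformly on this family to the model perimeter.
So eventually
\[
 P(h_q;B^+)\leq\Big(1-\frac1Q+\frac\eps2\Big)s+\frac qQ
 \qquad\text{for } 0\leq q\leq q_0,\text{ where } q_0\geq As .
\]

{\bf 3.} It remains to continue $h$ beyond $q_0$. Let $\xi$ be a coordinate of
weight one on $\G$. Given $E,E'\in\cC(B^+)$, form the set that equals $E'$ on
$\{\xi<t\}$ and $E$ elsewhere. As $t$ increases, this set moves from $E$ to
$E'$. By the product rule, as in \eqref{eq_paste}, its perimeter is at most
$P(E;B^+)+P(E';B^+)+CR^{Q-1}$. We thus have an equivariant join $*$ of singular
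simplices in $\cC(B^+)$.

Put $c=(1+T)h_{q_0}$, which is an invariant cycle, and define
$h_{q_0+1+j}=c*g_j$ for $j\geq0$. Then $\partial(c*g_0)=c$ and
$\partial(c*g_j)=(1+T)(c*g_{j-1})$, so $h$ is a flag. For $q>q_0$ we have
$\eps q\geq(C_1+1)s$, and $CR^{Q-1}\leq s$ when $R$ is large. Hence
\begin{align*}
 P(h_q;B^+)&\leq\Big(1-\frac1Q+\frac\eps2\Big)s+\frac qQ+C_1s+CR^{Q-1}\\
 &\leq\Big(1-\frac1Q+\frac\eps2\Big)s+\Big(\frac1Q+\eps\Big)q .
\end{align*}
So $\Ups_\tau(B^+)\leq(1-1/Q+\eps/2)s$. The other term in the definition of
$\Gamma_\tau(B)$ is $\mu(B^+)/(\theta R)$, which is at most $\eps s/4$ for
large $R$. The second claim follows.
\end{proof}

Packing with these balls gives a local form of the theorem.

\begin{lemma}\label{lem_local}
There is a neighborhood $O\subset\Om_0$ of $x_0$ such that, for every Jordan
set $V\Subset O$ and all sufficiently small $r$,
\begin{align}
 N\Big(V,(1-\eps)\frac{\sigma_0\mu(V)}r\Big)
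 &\leq(1+\eps)\frac{\sigma_0\mu(V)}{r^Q},\label{eq_locN}\\
 \Gamma_\tau(V)&\leq\Big(1-\frac1Q+2\eps\Big)\frac{\sigma_0\mu(V)}r .
 \label{eq_locG}
\end{align}
\end{lemma}

\begin{proof}
Fix a compact neighborhood $K\subset\Om_0$ of $x_0$ and a number
$\eps'\in(0,\eps)$. Take $J$ and $\Lambda$ from Lemma \ref{lem_pack} for $K$
and $\eps'$. Choose $R_1,\dots,R_J$ large enough for Lemma \ref{lem_ball}, with
$R_j\geq\Lambda R_{j+1}$ and $R_J\geq\Lambda C_K$. Then choose $O\subset K$ so
that Lemma \ref{lem_ball} holds for these $J$ values of $R$, all $x\in O$ and
all small $r$.

Pack $V$ with balls of radii $R_jr$. Lemma \ref{lem_LS} gives \eqref{eq_locN}.
The uncovered part $S$ has $\mu(S^*)\leq\eps'\mu(V)$, so
$\Gamma_\tau(S)\leq C\eps'\mu(V)/r$ by Lemma \ref{lem_rough}. If $\eps'$ is
chosen with $C\eps'\leq\eps\sigma_0$, subadditivity gives \eqref{eq_locG}.
\end{proof}

\section{Proof of Theorem \ref{thm_main}}\label{sec_proof}

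Fix $\eps\in(0,1/10)$ and keep the notation $\tau=\tau(r)$. Suppose that an
open set $U$ and a number $s>0$ satisfy, for all small $r$,
\begin{equation}\label{eq_hyp}
 N\Big(U,(1-\eps)\frac sr\Big)\leq(1+\eps)\frac s{r^Q},\qquad
 \Gamma_\tau(U)\leq\Big(1-\frac1Q+3\eps\Big)\frac sr .
\end{equation}
Use Lemma \ref{lem_LS} with $r^Q=(1+\eps)s/p$, and Lemma \ref{lem_paste} with
$r^Q=s/p$. For large $p$, they give
\begin{equation}\label{eq_conc}
 (1-2\eps)\,s^{1-1/Q}\leq p^{-1/Q}\omega_p(U)\leq(1+4\eps)\,s^{1-1/Q}.
\end{equation}

{\bf 1.} We first check the properties of $\sigma$. Let $x$ lie in the
neighborhood $O$ that Lemma \ref{lem_local} attaches to $x_0$, and let $V$ be a
small Jordan neighborhood of $x$. Then \eqref{eq_conc} holds for $V$ both with
$s=\sigma(x_0)\mu(V)$ and with $s=\sigma(x)\mu(V)$. Hence
$\sigma(x)/\sigma(x_0)=1+O(\eps)$, and $\sigma$ is continuous. Lemmas
\ref{lem_paste} and \ref{lem_rough} give
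$\omega_p(V)\leq C\mu(V)^{1-1/Q}p^{1/Q}$ for large $p$, with $C$ independent of
$V$. So $\sigma$ is bounded.

{\bf 2.} Let $\beta>0$ be small. Choose finitely many disjoint Jordan sets
$V_a$ with $\mu(\Om_0\setminus\bigcup V_a)\leq\beta$, each compactly contained
in the neighborhood that Lemma \ref{lem_local} attaches to some
$x_a\in\Om_0$. By step {\bf 1}, we can arrange that
\[
 s:=\sum_a\sigma(x_a)\mu(V_a)
 \quad\text{satisfies}\quad
 \Big|s-\int_{\Om_0}\sigma\,d\mu\Big|\leq\eps\int_{\Om_0}\sigma\,d\mu .
\]
We use the same $r$ on every $V_a$. This allots the index in proportion to
$\sigma(x_a)\mu(V_a)$, which is the case of equality in \eqref{eq_holder}. By
\eqref{eq_locN} and Lemma \ref{lem_LS}, the first inequality in \eqref{eq_hyp}
holds for $U=\Om$.

{\bf 3.} The rest of $\Om$ is covered by
\[
 S_1=\{x\in\Om:v(x)\leq\beta\}\quad\text{and}\quad
 S_2=\{x\in\Om:v(x)>\beta\}\setminus\bigcup_aV_a .
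\]
The closure of $S_2$ lies in $\partial\Om\cup(\Om_0\setminus\bigcup V_a)$, so
$\mu(S_2^*)\leq2\beta$ for small $r$. For such $r$, Lemma \ref{lem_rough} gives
\[
 \Gamma_\tau(S_1)+\Gamma_\tau(S_2)\leq
 \frac Cr\big(\beta^{1/(Q-1)}+\beta\big).
\]
This is at most $\eps s/r$ if $\beta$ is small enough. Adding \eqref{eq_locG}
over the sets $V_a$, we obtain the second inequality in \eqref{eq_hyp} for
$U=\Om$. So \eqref{eq_conc} holds for $\Om$, and letting $\eps\to0$ proves the
theorem. \qed

\begin{remark}
In \cite{LMN}, sweepouts are required to have no concentration of mass. The
theorem is unchanged under this convention. The lower bound holds for all
sweepouts. In each sweepout built above, the perimeter measures are dominated
by one fixed finite measure plus the areas of boundedly many coordinate slices.
Perimeter measures have no atoms, so these sweepouts do not concentrate.
\end{remark}

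\begin{proof}[Proof of Corollary \ref{cor_fef}]
Multiplying $\hat\mu$ by a constant $t$ multiplies perimeters by $t$. Lemma
\ref{lem_model} therefore gives
\begin{equation}\label{eq_scale}
 \sigma(\G,\hat X,t\hat\mu)=t^{1/(Q-1)}\sigma(\G,\hat X,\hat\mu).
\end{equation}
For $\Om=\partial D$, finite type is the bracket condition. We have $Q=4$, and
$\Om_0$ is the nonempty set of strongly pseudoconvex points. The perimeter
depends only on the quadratic form $\sum\langle X_i,\cdot\rangle^2$, so we may
work locally with an orthonormal frame $Y_1,Y_2$ of the complex tangent line.
Then $\lambda=|\mu(Y_1,Y_2,[Y_1,Y_2])|$ is the Levi curvature, up to a
universal factor.

The tangent group at $x\in\Om_0$ is the Heisenberg group. Its measure is
$\lambda(x)$ times the Haar measure that gives
$\hat Y_1,\hat Y_2,[\hat Y_1,\hat Y_2]$ unit volume. By \eqref{eq_scale},
$\sigma\,d\mu$ is a universal multiple of $\lambda^{1/3}d\mu$. So is
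Fefferman's measure (see \cite[Section 6]{Gup}), and it vanishes outside
$\Om_0$.
\end{proof}

The Grushin formula of Section \ref{sec_intro} follows from \eqref{eq_scale} in
the same way, since $\sigma=\pi$ for the Euclidean plane by \cite{CM}.

\section{Appendix: Tame Families in Carnot Groups}

We show that the index of $\cK(V',L)$ is carried by a finite complex of sets of
bounded Euclidean perimeter. Changing a set in one small cube at a time is the
interpolation technique of Almgren and Pitts \cite{Pi}. To cope with the
discontinuity of the perimeter, we record with each set a measure that
dominates it.

\begin{lemma}\label{lem_tame}
Let $V\Subset V'$ be bounded open subsets of a model $\G$, and suppose that
$N(V',L)>d$. Then there are a finite complex $Y$ with a free simplicial
involution and $\ind Y>d$, and a tame, continuous, equivariant family
$E:Y\to\cC(V)$ with $P(E(y);V)\leq L+1$ for all $y$.
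\end{lemma}

\begin{proof}
We choose small numbers $\eta,a,\theta,\delta$, in this order. Constants $C$
depend only on $\G$, $V'$, $L$ and $d$, while $C_a$ may also depend on $a$. A
\emph{grid} is a translate of the decomposition of $\R^n$ into cubes of side
$a$, and its \emph{walls} are the boundaries of the cubes. By \eqref{eq_area},
horizontal area in $V'$ is at most $C$ times Euclidean area.

{\bf 1.} \emph{The complex.} Let $\hat\cK$ consist of the pairs $(E,\nu)$,
where $\nu$ is a measure on $\overline{V'}$ of mass at most $L$ and
$P(E;\cdot)\leq\nu$ on $V'$. Give it the sum of the $L^1$ distance and the
bounded Lipschitz distance. It is compact by Lemma \ref{lem_usc} and lower
semicontinuity. The projection $\hat\cK/T\to\cK(V',L)/T$ is onto and has
compact convex fibers. By the Vietoris--Begle theorem it is an isomorphism in
\v Cech cohomology, so $\ind\hat\cK>d$.

Cover $\hat\cK$ by a finite invariant family of $\delta$-balls with centers
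$(E_i,\nu_i)$. The involution acts freely on the nerve, and a partition of
unity maps $\hat\cK$ equivariantly to it. Let $Y$ be the $d$-skeleton of the
nerve. Restriction to $Y/T$ is injective on $H^d$, so $\ind Y>d$. All the
choices below are made for one simplex of each pair $\{\Delta,T\Delta\}$ and
extended by equivariance.

{\bf 2.} \emph{The vertices.} Using (F3), replace $E_i$ by a smooth
approximation $E_i'$, and replace $\nu_i$ by
$\nu_i-P(E_i;\cdot)+P(E_i';\cdot)$. We may thus assume that each $E_i$ is
smooth, that $\nu_i$ has mass at most $L+\delta$, and that adjacent vertices
are at distance at most $4\delta$.

Fix a grid whose walls are null for all the $\nu_i$. Obtain $F_i$ from $E_i$ by
deleting those cubes of this grid that lie in $V'$ and in which $E_i$ has
perimeter greater than $\eta$. There are at most $C/\eta$ of them. Choose $a$
so small that $a^{n-1}\leq\eta^2$ and $3a\sqrt n$ is less than the Euclidean
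distance from $V$ to $\partial V'$. Then
\begin{itemize}
\item $P(F_i;\cdot)$ is at most $\nu_i$ plus a measure of mass $C\eta$;
\item $F_i$ has perimeter at most $C\eta$ in any cube of any grid, provided the
cube meets $V$.
\end{itemize}

{\bf 3.} \emph{The extension.} For a simplex $\Delta$ of positive dimension,
pick a vertex $i(\Delta)$. Let $D_\Delta$ be the set on which the sets $F_i$,
$i\in\Delta$, do not all agree. Its measure is at most $C(\delta+a^n/\eta)$,
which is at most $Ca\eta$ for small $\delta$. By averaging over translations,
we find a grid $\cG_\Delta$ whose walls $\Sigma_\Delta$ satisfy
\begin{equation}\label{eq_walls}
 \cH^{n-1}(\Sigma_\Delta\cap D_\Delta)\leq C\eta,\qquad
 \nu_{i(\Delta)}(\text{$2\theta$-neighborhood of }\Sigma_\Delta)\leq C\theta/a .
\end{equation}
Neighborhoods here are Euclidean. The admissible translations have positive
measure. We may therefore also require that $\Sigma_\Delta$ meet every
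$\partial F_i$, and the walls chosen for the proper faces of $\Delta$, in
$\cH^{n-1}$-null sets.

Fill the cubes of $\cG_\Delta$ that meet $V$ one after another, each by a moving
hyperplane. This gives an increasing family $Z_t$, $0\leq t\leq1$, continuous
in measure, with $Z_0=\emptyset$ and $Z_1\supset V$. At any time at most one
cube is partly filled. Put $E(i)=F_i\cap V$ at the vertices. If $E$ has been
defined on $\partial\Delta$ and $y_\Delta$ is the barycenter of $\Delta$, put
\[
 E\big((1-t)y+ty_\Delta\big)=\big(E(y)\setminus Z_t\big)\cup
 \big(F_{i(\Delta)}\cap Z_t\cap V\big),\qquad y\in\partial\Delta .
\]
This defines a continuous equivariant family on $Y$.

{\bf 4.} \emph{The estimate.} Let $y\in\Delta$. The construction of $E(y)$
involves at most $d$ grids, attached to a chain of faces of $\Delta$, and at
most $d$ partly filled cubes. The grids divide $V$ among at most $C_a$ open
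boxes. On each box outside the partly filled cubes, $E(y)$ agrees with a single
$F_i$, $i\in\Delta$. The partly filled cubes, with their moving hyperplanes,
contribute at most $C\eta$ to the perimeter away from the walls.

Almost everywhere on the walls of $\cG_{\Delta'}$, away from the moving
hyperplanes, the index $i$ can change only between vertices of $\Delta'$. So
$E(y)$ has boundary there only inside $D_{\Delta'}$. By step {\bf 2} and
\eqref{eq_walls},
\[
 P(E(y);V)\leq\sum_{\text{boxes }I}\ \max_{i\in\Delta}\nu_i(I)+C\eta .
\]
The measures $\nu_i$, $i\in\Delta$, are within $4\delta$ of each other. By
\eqref{eq_walls}, each gives mass at most $C(\theta/a+\delta/\theta)$ to the
$\theta$-neighborhood of the walls involved. In each box, test these measures
against a $(1/\theta)$-Lipschitz function that vanishes outside the box and
equals $1$ at distance at least $\theta$ from its boundary. This compares them
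all with $\nu_{i(\Delta)}$, and gives
\[
 P(E(y);V)\leq L+C\eta+C\theta/a+C_a\delta/\theta .
\]
With the parameters chosen in the stated order, the right side is at most
$L+1$. Finally, the boundary of $E(y)$ in $V$ lies in the finitely many
piecewise smooth hypersurfaces $\partial F_i$ and in boundedly many
hyperplanes. So the family is tame.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Be} A. Bella\"iche, \emph{The tangent space in sub-Riemannian
geometry}, Sub-Riemannian Geometry, Progr. Math. 144, Birkh\"auser, 1996.

\bibitem{CM} O. Chodosh and C. Mantoulidis, \emph{The $p$-widths of a surface},
Publ. Math. IH\'ES 137 (2023).

\bibitem{CHT} Y. Colin de Verdi\`ere, L. Hillairet and E. Tr\'elat,
\emph{Spectral asymptotics for sub-Riemannian Laplacians}, arXiv:2212.02920.

\bibitem{DH} A. De Rosa and A. Halavati, \emph{The anisotropic Weyl law and
Grassmannian equidistribution}, arXiv:2610.18599.

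\bibitem{DV} S. Don and D. Vittone, \emph{A compactness result for BV functions
in metric spaces}, Ann. Acad. Sci. Fenn. Math. 44 (2019).

\bibitem{FR} E. Fadell and P. Rabinowitz, \emph{Generalized cohomological index
theories for Lie group actions with an application to bifurcation questions for
Hamiltonian systems}, Invent. Math. 45 (1978).

\bibitem{FSS} B. Franchi, R. Serapioni and F. Serra Cassano,
\emph{Meyers--Serrin type theorems and relaxation of variational integrals
depending on vector fields}, Houston J. Math. 22 (1996).

\bibitem{GN} N. Garofalo and D.-M. Nhieu, \emph{Isoperimetric and Sobolev
inequalities for Carnot--Carath\'eodory spaces and the existence of minimal
surfaces}, Comm. Pure Appl. Math. 49 (1996).

\bibitem{Gr1} M. Gromov, \emph{Dimension, non-linear spectra and width},
Lecture Notes in Math. 1317, Springer, 1988.

\bibitem{Gr2} M. Gromov, \emph{Isoperimetry of waists and concentration of
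maps}, Geom. Funct. Anal. 13 (2003).

\bibitem{Gru} P. M. Gruber, \emph{Asymptotic estimates for best and stepwise
approximation of convex bodies II}, Forum Math. 5 (1993).

\bibitem{Gup} P. Gupta, \emph{Volume approximations of strongly pseudoconvex
domains}, arXiv:1412.8253.

\bibitem{Gu} L. Guth, \emph{Minimax problems related to cup powers and Steenrod
squares}, Geom. Funct. Anal. 18 (2009).

\bibitem{GL} L. Guth and Y. Liokumovich, \emph{Parametric inequalities and Weyl
law for the volume spectrum}, Geom. Topol. 29 (2025).

\bibitem{Je} F. Jean, \emph{Control of Nonholonomic Systems: from
Sub-Riemannian Geometry to Motion Planning}, Springer, 2014.

\bibitem{LOW} E. Le Donne, A. Ottazzi and B. Warhurst, \emph{Ultrarigid
tangents of sub-Riemannian nilpotent groups}, Ann. Inst. Fourier 64 (2014).

\bibitem{LMN} Y. Liokumovich, F. C. Marques and A. Neves, \emph{Weyl law for
the volume spectrum}, Ann. of Math. (2) 187 (2018).

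\bibitem{Me} G. M\'etivier, \emph{Fonction spectrale et valeurs propres d'une
classe d'op\'erateurs non elliptiques}, Comm. Partial Differential Equations 1
(1976).

\bibitem{NSW} A. Nagel, E. M. Stein and S. Wainger, \emph{Balls and metrics
defined by vector fields I: Basic properties}, Acta Math. 155 (1985).

\bibitem{OW} D. Ornstein and B. Weiss, \emph{Entropy and isomorphism theorems
for actions of amenable groups}, J. Analyse Math. 48 (1987).

\bibitem{OSS} P. Ozsv\'ath, A. Stipsicz and Z. Szab\'o, \emph{Concordance
homomorphisms from knot Floer homology}, Adv. Math. 315 (2017).

\bibitem{Pi} J. Pitts, \emph{Existence and Regularity of Minimal Surfaces on
Riemannian Manifolds}, Princeton University Press, 1981.

\bibitem{St} B. Staffa, \emph{Weyl law for 1-cycles}, arXiv:2410.23192.

\bibitem{Va} A. N. Varchenko, \emph{Obstructions to local equivalence of
distributions}, Math. Notes 29 (1981).

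\bibitem{Wa} J. W. Walker, \emph{A homology version of the Borsuk--Ulam
theorem}, Amer. Math. Monthly 90 (1983).

\bibitem{W} \emph{Weyl law for the $p$-width of $k$-cycles}, preprint,
arXiv:2612.08553.

\end{thebibliography}
\end{document}
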